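\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boG}{\mathcal{G}}
\newcommand{\boU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\title[Minimal hypersurfaces in asymptotically flat manifolds]{Degree theory and minimal hypersurfaces in asymptotically flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chodosh and Ketover, and then Mazet and Rosenberg, used degree theory to find minimal planes through prescribed points of an asymptotically flat $3$-manifold without closed minimal surfaces. We develop a degree argument in dimensions $4$ to $7$, where smooth compactness fails. After an arbitrarily small compactly supported change of the metric, any given point lies on a smooth properly embedded minimal hypersurface with one planar end. For a generic metric, these hypersurfaces are dense. The proof shows that the Allen--Cahn energy is finite dimensional up to an arbitrarily small error, uniformly in the width of the interface.
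\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an asymptotically flat manifold in which no closed hypersurface is minimal. In dimension $3$, Chodosh and Ketover \cite{ChKe} proved that each point of $M$ lies on a properly embedded minimal plane. Mazet and Rosenberg \cite{MaRo} showed that one can prescribe three points, or a point and a tangent plane. Both papers count minimal disks in large balls, using the degree theory of Tomi--Tromba \cite{ToTr} and White \cite{Whi1}. This requires the smooth compactness of embedded minimal disks. In higher dimension no such compactness is available: smooth minimal hypersurfaces of bounded area and fixed topology can converge to a singular cone.

In this paper $M$ has dimension $n+1$ with $3\le n\le6$. We prove the following (Theorems~\ref{th:closing}, \ref{th:generic} and \ref{th:points}).
\begin{itemize}
\item Let $q\in M$. After an arbitrarily small compactly supported change of the metric, $q$ lies on a smooth, connected, properly embedded minimal hypersurface with one planar end.
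\item For a generic metric, the union of these hypersurfaces is dense in $M$.
\item For every metric, any $n+1$ points lie on a connected stationary integral varifold with one planar end.
\end{itemize}
There is no curvature assumption, and no rate of decay is imposed on the metric.

The third statement comes from the Leray--Schauder degree of the Allen--Cahn equation. The first two are harder because they assert smoothness. Limits of Allen--Cahn solutions are smooth when the Morse indices stay bounded, and a degree argument gives no information on the index. We obtain an index bound from the next result (Theorem~\ref{th:finite}), which holds in any closed manifold.

\begin{thm*}
Let $E_\eps$ be the Allen--Cahn energy of a closed Riemannian manifold, and let $A,\eta>0$. There is an integer $K$ with the following property for all small $\eps$. The set $\{|u|\le1,\ E_\eps(u)\le A\}$ has a deformation along which the energy rises by at most $\eta$, and whose final map factors through $[0,1]^K$.
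\end{thm*}

Thus a homology class of high degree in a sublevel set dies almost as soon as it appears. So critical points of high index can be left out of an Euler characteristic. Suppose that no solution of low index passes near $q$, even for nearby metrics. We can then define the Euler characteristic of the solutions that have $q$ on their positive side. It does not change when the boundary moves across a large sphere, yet it starts at $1$ and ends at $0$. Sorting solutions by the side on which $q$ lies is the idea of the flip argument of \cite{ChKe}.

Under stronger decay assumptions, Eichmair--Koerber \cite{EiKo} and He--Shi--Yu \cite{HSY1,HSY2} constructed complete area minimizing hypersurfaces in these dimensions. They foliate a region far from the core, but do not reach an arbitrary point. In closed manifolds, generic density is a theorem of Irie, Marques and Neves \cite{IMN}. Their proof uses the Weyl law, and does not control the area as one must in order to get a single planar end. Morse inequalities for the area, with a fixed bound on the index, were proved in \cite{MMN}. Neglecting short-lived homology classes is the point of view of persistent homology, which goes back to Morse (see \cite{BMS}).

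Our results are weaker than the three dimensional ones in some respects. We do not control the topology of the hypersurface. We do not know whether the change of metric is needed for smoothness, nor whether a smooth hypersurface can be found near $n+1$ given points. We also leave open the question of \cite{MaRo} on minimal planes in non-positive curvature.

Section~\ref{sec:phase} collects facts about phase transitions. The theorem above is proved in Section~\ref{sec:finite}. Section~\ref{sec:degree} contains the degree argument in a large ball, and Section~\ref{sec:flat} passes to the whole manifold. Two parabolic estimates are proved in the appendix.

\section{Phase transitions}\label{sec:phase}

We write $m=n+1$. Let $W$ be a smooth even function with $W(u)=\frac12(1-u^2)^2$ for $|u|\le2$ and $1\le W''\le C$ for $|u|\ge2$. For $\eps>0$ set
$$
e=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad
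\xi=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps,\qquad
T=e\,g-\eps\,du\otimes du,
$$
and $E(u)=\int e$. We omit $\eps$ from the notation. A \emph{solution} is a critical point of $E$, so that $\eps^2\Delta u=W'(u)$. For a solution, $T$ is divergence free. We write $\wedge$ and $\vee$ for the minimum and the maximum. As in \cite{Dey}, we cut and paste by means of the identity
\begin{equation}\label{eq:lattice}
E(u\wedge v)+E(u\vee v)=E(u)+E(v).
\end{equation}

Let $\Phi(u)=\int_{-1}^u(1-s^2)\,ds$ and $\sigma=\Phi(1)$. On a closed manifold $N$, let $\boH=\{u\in H^1(N):|u|\le1\}$, with the $H^1$ topology. Put $\bar d(u,v)=\|\Phi(u)-\Phi(v)\|_{L^1}$. For $u\in\boH$ we have $|\nabla\Phi(u)|\le e$. By Modica's theorem \cite{Mod}, if $\eps_i\to0$ and $u_i\in\boH$ has bounded energy, then along a subsequence
\begin{equation}\label{eq:modica}
\Phi(u_i)/\sigma\to 1_D\ \text{ in }L^1,\qquad \sigma\Per(D)\le\liminf E(u_i).
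\end{equation}

We fix a smooth odd non-decreasing profile $\theta=\theta_\eps$. It equals $\tanh(s/\eps)$ for $|s|\le\sqrt\eps/2$ and $1$ for $s\ge\sqrt\eps$. In between, $1-\theta$ and $\theta'$ are smaller than any power of $\eps$.

The next theorem is due to Hutchinson--Tonegawa \cite{HuTo}, Tonegawa--Wickramasekera \cite{ToWi} and Guaraco \cite[Section~3 and Appendix~B]{Gua}.

\begin{thm}\label{th:limit}
Let $g_i\to g$ smoothly on an open $m$-manifold, and let $\eps_i\to0$. Let $u_i$ be solutions for $(g_i,\eps_i)$ with $|u_i|\le1$ and bounded energy. Along a subsequence, there is a stationary integral $n$-varifold $V$ with the following properties.
\begin{itemize}
\item As measures, $e_i\to\sigma\|V\|$ and $T_i\to\sigma P\,\|V\|$, where $P$ is the projection on the tangent plane of $V$.
\item $|u_i|\to1$ locally uniformly outside $\spt V$.
\item If $3\le m\le7$ and the Morse indices of the $u_i$ are bounded, then $\spt V$ is a smooth embedded minimal hypersurface.
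\end{itemize}
\end{thm}

The references state this for a fixed metric. Their proofs are local, and depend on the metric only through local bounds on it and its derivatives. So they apply unchanged to a converging sequence of metrics.

The absence of closed minimal hypersurfaces enters through a theorem of White \cite[Section~2]{Whi2}.

\begin{thm}\label{th:white}
Let a compact connected manifold of dimension $m\le7$ have non-empty strictly mean convex boundary. If it contains no closed embedded minimal hypersurface, then it contains no non-zero stationary $n$-varifold, rectifiable or not.
\end{thm}

We also need two estimates for the gradient flow
\begin{equation}\label{eq:flow}
\partial_tu=\Delta u-\eps^{-2}W'(u).
\end{equation}
They are variants of estimates in \cite{HuTo,Ilm}. We prove them in Appendix~\ref{app}, because our initial data satisfy only a bound on the total energy.

\begin{lem}\label{lem:disc}
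Let $u$ solve \eqref{eq:flow} on $U\times(0,t_1]$, with $|u|\le1$. On each compact subset, $\xi\le C\eps^{1/4}(1+e)$ for $\eps<\eps_0$. The constants $C$ and $\eps_0$ do not depend on $u$, and they are uniform over compact families of metrics.
\end{lem}

\begin{lem}\label{lem:flow}
Let $N$ be closed and $A,t_1>0$. There is $\Lambda$ such that the following holds for small $\eps$. Let $u$ solve \eqref{eq:flow} with $u(0)\in\boH$ and $E(u(0))\le A$, and let $S=\{|u(t_1)|\le\frac12\}$. If $\eps\le r\le s$, an $r$-separated subset of $S\cap B(z,s)$ has at most $\Lambda(s/r)^n$ points.
\end{lem}

Throughout, $\gamma$ is a smooth non-increasing function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Homology has coefficients in $\Z/2\Z$.

\section{Deforming a sublevel set to finite dimension}\label{sec:finite}

In this section $N$ is a closed Riemannian manifold of any dimension $m\ge3$.

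\begin{thm}\label{th:finite}
Given $A,\eta>0$, there are $K$ and $\eps_0$ with the following property. For $\eps<\eps_0$ there is a homotopy $h_s:\{u\in\boH:E(u)\le A\}\to\boH$, $s\in[0,1]$, starting at the inclusion, such that
\begin{enumerate}
\item $E(h_su)\le E(u)+\eta$ and $\bar d(h_su,u)\le\eta$;
\item $h_1$ is a continuous map into $[0,1]^K$ followed by a continuous map $[0,1]^K\to\boH$.
\end{enumerate}
\end{thm}

We will cover $N$ by finitely many balls with fixed centers, and replace $u$ by $1$ or $-1$ on each of them. The result depends only on the radii. The problem is to choose the radii continuously in $u$ and at a small total cost.

\subsection{Painting balls}

Fix $r_0\le\frac12$ so small that the balls of radius $10r_0$ are nearly Euclidean in normal coordinates. For $0\le r\le r_0$ let
$$
\alpha_{x,r}=\theta\big(d(x,\cdot)-r+\sqrt\eps\big).
$$
This function is $1$ outside $B(x,r)$ and $-1$ on $B(x,r-2\sqrt\eps)$. To \emph{paint} $B(x,r)$ negative is to replace $v$ by $v\wedge\alpha_{x,r}$. To paint it positive is to replace $v$ by $v\vee(-\alpha_{x,r})$. These operations are continuous in $(v,r)$, both in $H^1$ and in $C^0$. They do nothing when $r=0$.

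We put $f=\Phi(v)/\sigma$ when we paint negative, and $f=1-\Phi(v)/\sigma$ when we paint positive. So $f$ approximates the indicator function of the phase being erased.

\begin{lem}\label{lem:paint}
There are $C_0,\kappa_0>0$, depending only on $N$, with the following property. Let $v\in\boH$ be Lipschitz with $E(v)\le A$. Let $v'$ be obtained by painting at most $K$ balls $B_i$, of radii $r_i$, with the same sign. For $y\in\bigcup B_i$, let $\bar r(y)$ be the largest radius of a ball $B_i$ containing $y$. Put
$$
\mathrm{cost}=\max\big(E(v')-E(v),\ \bar d(v,v')\big).
$$
\begin{enumerate}
\item We always have $\mathrm{cost}\le C_0\sum r_i^n$.
\item If the mean of $f$ on each $B_i$ is at most $\kappa\le\kappa_0$, then both $\mathrm{cost}$ and $\int_{\bigcup B_i}f/\bar r$ are at most $C_0\kappa^{1/m}A+o(1)$.
\item If $f\le\frac12$ on each $B_i$, then $\mathrm{cost}\le o(1)$.
\end{enumerate}
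Here $o(1)\to0$ as $\eps\to0$, uniformly when $A$ and $K$ are fixed.
\end{lem}

The main term in (2) depends neither on the number of balls nor on the range of their radii. Estimates of a similar kind appear in Weigt's work on maximal functions \cite{Wei}.

\begin{proof}
We may assume that the sign is negative. Item (1) follows from \eqref{eq:lattice} and $E(\alpha_{x,r})\le Cr^n$.

Consider a single ball $B=B(x,r)$ with $r\ge4\sqrt\eps$. Write $\alpha=\alpha_{x,r}$ and $d=d(x,\cdot)$. The field $X=\min(2d/r,1)\nabla d$ satisfies $|X|\le1$ and $|\Div X|\le C/r$ on $B$. It equals $\nabla d$ where $\nabla\alpha\ne0$. Since $v\vee\alpha=\alpha$ on $\partial B$, an integration by parts gives
$$
E(v\vee\alpha)\ge\int_B\la\nabla\Phi(v\vee\alpha),X\ra
\ge E(\alpha)-o(1)-\frac Cr\int_B\big(\Phi(v\vee\alpha)-\Phi(\alpha)\big).
$$
By \eqref{eq:lattice},
\begin{equation}\label{eq:oneball}
E(v\wedge\alpha)-E(v)\le\frac Cr\int_B\big(\Phi(v)-\Phi(v\wedge\alpha)\big)+o(1).
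\end{equation}
For $0<r<4\sqrt\eps$ this holds by (1).

The operations commute, so we may perform them by decreasing radius. Let $U$ be the $2\sqrt\eps$-neighborhood of $\bigcup\partial B_i$. Its volume is $o(1)$. At a point $y\notin U$ the function changes at most once, when a ball of radius $\bar r(y)$ is painted. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_i r_i^{-1}\int_{B_i}|w|\le CK\|w\|_{L^m}
\end{equation}
for every function $w$. Summing \eqref{eq:oneball}, and using \eqref{eq:holder} with $w=1_U$, we get
$$
\mathrm{cost}\le C\int_{\bigcup B_i}f/\bar r+o(1).
$$
On $\{f\le\frac12\}$ we have $f\le CW(v)$, and $\int W(v)\le\eps A$. By \eqref{eq:holder}, this set contributes $o(1)$ to the integral. This proves (3).

For (2), it remains to bound $\int_Y1/\bar r$, where $Y=\{f>\frac12\}\cap\bigcup B_i$. For $y\in Y$, let $B_y$ be the first ball of radius $\bar r(y)$ that contains $y$. We work in normal coordinates at its center. Let $B'$ be the image of the concentric ball $\frac12B_y$ by the homothety of center $y$ and ratio $\delta=C\kappa^{1/m}\le1$. The constant is chosen so that the mean of $f$ on $B'$ is at most $\frac14$. Let $G(y)$ be the convex hull of $y$ and $B'$. Integrating along the segments from $y$ to $B'$ gives
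\begin{equation}\label{eq:cone}
1\le C\int_{G(y)}|\nabla f|(z)\,d(y,z)^{-n}\,dz.
\end{equation}
Each $z\in G(y)$ satisfies
\begin{equation}\label{eq:deep}
d(y,z)\le C\delta\,\bar r(y)\qquad\text{and}\qquad B\big(z,c\,d(y,z)\big)\subset B_y.
\end{equation}

Fix $z$, and let $Y_z=\{y\in Y:z\in G(y)\}$. Choose $y_0\in Y_z$ such that $Y_z\subset \overline B(z,2l)$, where $l=d(y_0,z)$. We claim that $\bar r\ge c'l/\delta$ on $Y_z$. If $d(y,z)\ge cl$, this is the first inequality in \eqref{eq:deep}. Otherwise $y\in B_{y_0}$, so $\bar r(y)\ge\bar r(y_0)\ge l/(C\delta)$. The claim gives
$$
\int_{Y_z}\frac{d(y,z)^{-n}}{\bar r(y)}\,dy\le C\delta.
$$
By \eqref{eq:cone} and Fubini's theorem, $\int_Y1/\bar r\le C\delta\int|\nabla f|\le C\delta A$.
\end{proof}

\subsection{The deformation}

We may assume $\eta\le1$. The Cauchy--Schwarz inequality gives $\bar d(u(t),u(0))\le A\sqrt{2t}$ along the flow \eqref{eq:flow}. Fix $t_1>0$ with $A\sqrt{2t_1}\le\eta/4$. The homotopy starts by running the flow up to time $t_1$. This does not increase the energy, and $v=u(t_1)$ depends continuously on $u$ in $C^1$. Put $S=\{|v|\le\frac12\}$.

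Choose positive numbers $\kappa_j$, $j\ge1$, with $\sum_j C_0\kappa_j^{1/m}(A+1)\le\eta/4$. We take them all smaller than a small constant that depends only on $N$.

Let $L$ be a large integer, to be fixed later. We define scales $\rho_0\ge\dots\ge\rho_L$ and maximal $\rho_j$-separated sets $X_j\subset N$. First, $\rho_0=1/L$. Then we take $\rho_j$ so small that the $4\rho_j$-neighborhood of any union of $2\sum_{i<j}\#X_i$ spheres of radius at most $r_0$ has volume at most $1/L$. These choices do not depend on $\eps$ or $u$. We assume $2\sqrt\eps<\rho_L$.

\smallskip
\emph{Stage $0$.} For each $x\in X_0$ and each sign $\pm$, paint with this sign the ball of center $x$ and radius
$$
\int_0^{5\rho_0}\gamma\Big(\sup_{B(x,s)}(1\mp v)\Big)ds.
$$
We have $\pm v>0$ on this ball. If $B(x,5\rho_0)$ misses $S$, one of the two radii is $5\rho_0$. Call the resulting function $v_0$.

\smallskip
\emph{Stage $j$, for $1\le j\le L$.} We paint with the sign $(-1)^j$. Let $f_j$ be the function $f$ associated with $v_{j-1}$ and this sign. For each $x\in X_j$, paint the ball of center $x$ and radius
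\begin{equation}\label{eq:radius}
\int_0^{r_0}\gamma\Big(\frac1{\kappa_j}\,\sup_{s'\le s}\frac1{|B(x,s')|}\int_{B(x,s')}f_j\Big)ds.
\end{equation}
The mean of $f_j$ is at most $\kappa_j$ on this ball and on all smaller concentric balls. Call the result $v_j$.

\smallskip
\emph{Last stage.} The \emph{depth} of a point $y$ is the maximum of $r-d(x,y)$ over all balls $B(x,r)$ used so far. For each $x\in X_0$, paint negative the ball of center $x$ whose radius is $5\rho_0-\mathrm{depth}(x)$, truncated to $[0,2\rho_0]$. Let $\nu(u)$ be the number of these balls that are not empty.

\smallskip
All radii are continuous functions of $u$. Each stage becomes a homotopy when its radii are multiplied by a parameter that runs from $0$ to $1$. By Lemma~\ref{lem:paint}, the cost of stages $0$ to $L$ is at all times at most $\eta/4+o(1)$. The last stage costs at most $C_0\nu(u)(2\rho_0)^n$.

At the end, each point of $N$ lies at distance at least $\rho_0$ inside some painted ball. When that ball is painted, the previous value at the point is forgotten. So the final function is the one obtained by applying the same operations to the constant $1$. It is a continuous function of the list of radii, and the length $K$ of this list does not depend on $\eps$. Theorem~\ref{th:finite} therefore follows from the next proposition.

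\subsection{The last stage is cheap}

\begin{prop}\label{prop:cheap}
For each $\eta'>0$ there is $L$ such that $\nu(u)\rho_0^n\le\eta'$ for all small $\eps$ and all $u$.
\end{prop}

\begin{proof}
Suppose not. For each large $L$ choose a counterexample $u$, with $\eps$ so small that all the terms $o(1)$ above are less than $1/L$. Let $L\to\infty$ along a diagonal subsequence. For each fixed $j\ge1$, by \eqref{eq:modica}, $f_j$ converges in $L^1$ to the indicator function of a set $D_j$ of finite perimeter. The set of centers and radii used at stage $j$ converges to a compact subset of $N\times[0,r_0]$. Let $\boB_j$ be the corresponding family of open balls of positive radius. Since the signs alternate, the following hold up to null sets.
\begin{itemize}
\item[(a)] If $B\in\boB_j$, then $|B\cap D_j|\le\kappa_j|B|$ and $B\subset D_{j+1}$.
\item[(b)] $D_j\cap D_{j+1}$ is covered by the closures of the balls of $\boB_j$.
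\end{itemize}
For (b), note that $D_j\cap D_{j+1}$ is the set where stage $j$ changes the phase. By Lemma~\ref{lem:paint}(2), the volume changed at points where $\bar r<\rho$ is at most $C\rho$, for every $\rho>0$.

Let $F$ be the compact set of points that lie in no ball of any $\boB_j$. We show in two steps that $F$ has zero $n$-dimensional Hausdorff measure.

\smallskip
\emph{Step 1. If $D_j$ has density $0$ at $y$, or if $y$ is in the reduced boundary of $D_j$, then $y\notin F$.}

The blow-up of $D_j$ at $y$ is empty or a half-space. Fix $\mu>0$ much smaller than $\kappa_j$. For small $s$ there is then a point $x_0$ with $d(x_0,y)=(1-\mu)s$ and
$$
|D_j\cap B(x_0,(1+\mu)s)|\le C\mu s^m,\qquad |D_j\cap B(x_0,s/2)|=o(s^m).
$$
Fix a small $s$, and take $L$ large. For at least half of the points $x'\in B(x_0,\mu s/4)$, the mean of $f_j$ on $B(x',s')$ is much smaller than $\kappa_j$ for all $s'\le(1+\mu/2)s$. For $s'\ge s/4$ this follows from the first estimate. For $s'\le s/4$ it follows from the second, and the weak $L^1$ bound for the maximal function.

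The function $v_{j-1}$ is locally equal to $\pm1$, except within distance $6\rho_0$ of $S$ or within distance $2\sqrt\eps$ of the boundary of an earlier ball. By Lemma~\ref{lem:flow} and the choice of $\rho_j$, the $2\rho_j$-neighborhood of this exceptional set has volume $O(1/L)$. So we can choose $x'$ as above such that $f_j$ is constant, equal to $0$ or $1$, on $B(x',2\rho_j)$. The constant must be $0$.

Let $x\in X_j$ be within distance $\rho_j$ of $x'$. The mean of $f_j$ on $B(x,s')$ is zero for $s'\le\rho_j$. For $\rho_j\le s'\le s$ it is at most $\kappa_j/2$, by comparison with $B(x',s'+\rho_j)$. So the radius \eqref{eq:radius} is at least $s$. Since $d(x,y)\le(1-\mu/2)s$, a limit of these balls contains $y$.

\smallskip
\emph{Step 2. There is no $y\in F$ at which all the $D_j$ have density $1$.}

Suppose there is one. We claim that, for each $j$ and each unit vector $w\in T_yN$, some ball of $\boB_j$ has $y$ on its boundary, with an inner normal at $y$ that makes an angle at most $\pi/2$ with $w$.

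By (a), each ball of $\boB_j$ is at least half filled by $N\setminus D_j$, which has density $0$ at $y$. So there is $s_0>0$ such that, for $s<s_0$, no ball of $\boB_j$ with radius in $[s,s_0]$ meets $B(y,s)$. By Vitali's covering lemma, the closures of those with radius at most $s$ cover a volume $o(s^m)$ in $B(y,s)$. Now $D_j\cap D_{j+1}$ has density $1$ at $y$. By (b), there are points $y_k\to y$, arriving from the direction $w$, which lie in the closures of balls of $\boB_j$ of radius at least $s_0$. None of these open balls contains $y$, so their centers $x_k$ satisfy $d(x_k,y_k)\le d(x_k,y)$. A limit of these balls proves the claim.

By induction we find balls $B_j\in\boB_j$ with $y\in\partial B_j$, whose consecutive inner normals make angles at most $\pi/2$. Let $r_j$ be their radii. By (a), $B_j\subset D_{j+1}$, and so
$$
c\min(r_j,r_{j+1})^m\le|B_j\cap B_{j+1}|\le\kappa_{j+1}|B_{j+1}|.
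$$
Since $\kappa_{j+1}$ is small, this forces $r_{j+1}\ge2r_j$ for all $j$. But the radii are bounded, a contradiction.

\smallskip
By Federer's theorem \cite[Theorem~3.61]{AFP}, outside a set of zero $n$-dimensional measure each point has density $0$ or $1$ for $D_j$, or lies in its reduced boundary. So $F$ has zero $n$-dimensional measure. Cover it by finitely many open balls $B(z_k,s_k)$, with $\sum s_k^n$ as small as we wish. The rest of $N$ is compact, and is covered by finitely many balls of the families $\boB_j$. For large $L$ its points therefore have depth greater than $5\rho_0$.

Hence the center $x$ of a non-empty ball of the last stage lies in some $B(z_k,s_k)$. It is also within distance $5\rho_0$ of $S$, because of stage $0$. Lemma~\ref{lem:flow} gives $\nu(u)\rho_0^n\le C\Lambda\sum s_k^n$. This is less than $\eta'$ for a suitable cover, a contradiction.
\end{proof}

\section{A solution of bounded index near a given point}\label{sec:degree}

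From now on $3\le n\le6$, and $(M,g)$ is a connected asymptotically flat manifold without boundary. This means that the complement of a compact set is identified with the complement of a ball in $\R^{m}$, where $g=g_0+h$ and $r^j|D^jh|\to0$ as $r=|x|\to\infty$, for $0\le j\le5$. We assume that $M$ contains no closed embedded minimal hypersurface. We denote by $M_R$ the compact region bounded by $\{r=R\}$.

Fix a small ball $B$ centered at $q\in M$. Let $0\le\phi\le1$ be supported in the doubled ball $2B$ and equal to $1$ on $B$. Choose an orthonormal frame $e_1,\dots,e_m$ on $2B$, with dual frame $e^i$, and set
$$
g_\lambda=g+\lambda\phi\,(e^1\otimes e^1+e^2\otimes e^2).
$$
The volume form is multiplied by $1+\lambda\phi$. So the energy for $g_\lambda$ is exactly $E+\lambda Q$, where
$$
Q(u)=\int\phi\Big(\frac\eps2\sum_{i\ge3}(e_iu)^2+\frac{W(u)}\eps\Big).
$$

As in \cite{MaRo}, our boundaries are parallels of a large sphere. For $\omega\in\S^n$ and $|t|\le R+1$, let $d_{\omega,t}$ be the signed $g$-distance to the coordinate hyperplane $\{\omega\cdot x=t\}$, positive where $\omega\cdot x>t$. Let $b_{\omega,t}$ be the restriction of $\theta(d_{\omega,t})$ to $\partial M_R$. For small $\eps$ it is smooth, and it is the constant $\mp1$ when $t=\pm(R+1)$. When $\omega$ is the last coordinate vector we write $d_t$ and $b_t$.

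\begin{thm}\label{th:index}
Let $R$ be large and $\lambda_0>0$. There are $K'$ and $Q_0>0$ with the following property. For every small $\eps$, there are $t$ and $|\lambda|\le\lambda_0$, and a solution $u$ in $(M_R,g_\lambda)$ with boundary values $b_t$, such that $u$ has Morse index at most $K'$ and $Q(u)\ge Q_0/2$.
\end{thm}

The proof takes up this section. We may assume that $\lambda_0\le\frac12$ is small.

\subsection{The energy bound}

Fix a large $\rho$ such that $2B\subset M_{\rho/2}$ and the Hessian of $r^2/2$ is close to $g$ for $r\ge\rho/2$. By Theorem~\ref{th:white}, no non-zero stationary $n$-varifold is supported in $M_\rho$. By the Hahn--Banach theorem, some vector field $Y$ has $\Div_PY>0$ for all tangent hyperplanes $P$ over $M_\rho$. We may take $Y$ supported in $M_{2\rho}$. For small $\kappa>0$, the field
$$
Z=\big(1-\gamma(r/\rho)\big)\,r\nabla r+\kappa Y
$$
then satisfies
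\begin{equation}\label{eq:Z}
\Div_PZ\ge c>0\quad\text{for all tangent hyperplanes $P$ of $M$.}
\end{equation}
This remains true for $g_\lambda$ when $|\lambda|\le\lambda_0$. We denote by $\omega_n$ the volume of the unit ball of $\R^n$.

\begin{lem}\label{lem:energy}
Let $u$ be a solution in $(M_R,g_\lambda)$ with boundary values $b_{\omega,t}$. Then $|u|\le1$. As $\eps\to0$, uniformly in $u,\lambda,\omega,t$,
$$
cE(u)-o(1)\le\int_{M_R}\la T,\nabla Z\ra\le(1+\delta_R)\,\sigma n\omega_nR^n+o(1),
$$
where $\delta_R\to0$ as $R\to\infty$. If $|t|=R+1$, then $E(u)=o(1)$.
\end{lem}

\begin{proof}
The maximum principle gives $|u|\le1$. With $P=(\nabla u)^\perp$ we have
$$
\la T,\nabla Z\ra=\eps|\nabla u|^2\Div_PZ-\xi\Div Z.
$$
Also $e=\eps|\nabla u|^2-\xi$, and $\Div Z\ge c$ by \eqref{eq:Z}. On $M_{2\rho}$, Lemma~\ref{lem:disc} then gives $\la T,\nabla Z\ra\ge ce-C\eps^{1/4}(1+e)$. Outside $M_{2\rho}$ the tensor $\nabla Z$ is close to $g$, and $\la T,\nabla Z\ra\ge e$ because $m\ge4$. This proves the lower bound.

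The field $Z$ is normal to $\partial M_R$. By the divergence theorem,
$$
\int_{M_R}\la T,\nabla Z\ra=\int_{\partial M_R}|Z|\big(e-\eps(\partial_\nu u)^2\big).
$$
The last bracket is at most the energy density of $b_{\omega,t}$ on $\partial M_R$. This density is zero if $|t|=R+1$. In general it is at most $\eps^{-1}\cosh^{-4}(d_{\omega,t}/\eps)+o(1)$, and $\int_\R\cosh^{-4}=\sigma$. The image of the Euclidean area of $\partial M_R$ under $x\mapsto\omega\cdot x$ has density
$$
n\omega_nR\,(R^2-s^2)^{(n-2)/2}\le n\omega_nR^{n-1}.
$$
The upper bound follows, since $g\to g_0$ at infinity.
\end{proof}

The proof also shows that the negative part of $\la T,\nabla Z\ra$ has integral $o(1)$. So any varifold $V$ in the interior of $M_R$ obtained from these solutions by Theorem~\ref{th:limit} satisfies
\begin{equation}\label{eq:mass}
\int\Div_PZ\,dV\le(1+\delta_R)\,n\omega_nR^n.
\end{equation}

\subsection{Homology of high degree}

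We now fix $R$. Let $E_t$ be the restriction of $E$ to the affine space of functions in $H^1(M_R)$ with boundary values $b_t$. By Lemma~\ref{lem:energy}, there is $A$ such that all critical values of $E_t$ are less than $A-1$, for all $t$ and all small $\eps$.

\begin{prop}\label{prop:tame}
For each $\eta>0$ there is $K\ge1$ such that the map
$$
H_K(\{E_t<c\})\longrightarrow H_K(\{E_t<c+\eta\})
$$
is zero for all small $\eps$, all $t$ and all $c\in\R$.
\end{prop}

\begin{proof}
The functional $E_t$ satisfies the Palais--Smale condition. So for $c\ge A$ the sublevel set has the homology of a point. Assume $c<A$. Linear interpolation between $u$ and its truncation to $[-1,1]$ does not increase the energy. So it is enough to deform the functions with $|u|\le1$.

Make the metric Euclidean outside $M_{3R}$ without changing it on $M_{2R}$. Cut $M$ along the boundary of the cube $[-5R,5R]^m$ and identify opposite faces. This gives a closed manifold $N\supset M_R$. On $N\setminus M_{R/2}$, let $\Omega_t=\{t<x_m<4R\}$. Let $\bar u_t$ be $\theta$ of the signed distance to the two hyperplanes that bound $\Omega_t$, positive in $\Omega_t$. We extend $u$ by $\bar u_t$ outside $M_R$, and call the extension $\hat u\in\boH$. Its energy is bounded independently of $\eps$ and $t$.

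Let $\varrho$ be the signed distance to $\partial M_R$, positive inside. For $|s|\le\sqrt\eps$ put
$$
w_s^+=\bar u_t\vee\theta(\varrho+s),\qquad w_s^-=\bar u_t\wedge\big(-\theta(\varrho+s)\big),
$$
extended by $1$ and $-1$ on $M_{R/2}$. Put $\Pi_s(v)=(v\wedge w_s^+)\vee w_s^-$. Then $\Pi_{\sqrt\eps}(\hat u)=\hat u$. Outside $M_R$ we have $\Pi_s(\hat u)=\bar u_t$ for all $s$, and $\Pi_{-\sqrt\eps}(v)=\bar u_t$ for all $v\in\boH$.

Along any sequence with $\eps\to0$ and $t\to t_0$, the function $\Phi(w_s^+)/\sigma$ converges to the indicator function of $\Omega_{t_0}\cup M_R$. Its energy converges to $\sigma\Per(\Omega_{t_0}\cup M_R)$. Indeed, each of the two profiles contributes only within distance $2\sqrt\eps$ of the complement of the other set, and the two boundaries meet in a set of zero area. The same holds for $w_s^-$ and $\Omega_{t_0}\setminus M_R$. By \eqref{eq:modica} and an argument by contradiction, there is $\eta'\in(0,\eta/4)$ such that, for small $\eps$ and all $s,t$,
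$$
v\in\boH,\quad\bar d(v,w_s^\pm)\le2\eta'\quad\Longrightarrow\quad E(v)\ge E(w_s^\pm)-\eta/4.
$$
We have $w_s^-\le\hat u\le w_s^+$ outside a set of volume $o(1)$. So if $\bar d(v,\hat u)\le\eta'$, this implication applies to $v\vee w_s^+$ and to $v\wedge w_s^-$. Using \eqref{eq:lattice} twice, we get $E(\Pi_sv)\le E(v)+\eta/2$.

Let $h_s$ be given by Theorem~\ref{th:finite} for the error $\eta'$. First deform $\hat u$ to $\Pi_{-\sqrt\eps}(\hat u)$ through the functions $\Pi_s(\hat u)$. Then follow $\Pi_{-\sqrt\eps}(h_s\hat u)$. The function stays equal to $\bar u_t$ outside $M_R$, so we obtain a homotopy of $\{E_t<c\}$ inside $\{E_t<c+\eta\}$. Its final map factors through the preimage of $\{E_t<c+\eta\}$ in a cube of fixed dimension. An open subset of a cube has no homology above that dimension.
\end{proof}

\subsection{The side of the point}

Let $\ell(u)=\int u\phi_0$, where $\phi_0\ge0$ is smooth, is supported in $B$, and has integral $1$. Let $\tau:\R\to[-1,1]$ be smooth, with $\tau(s)=\pm1$ for $\pm s\ge\frac12$. For a small $Q_0>0$ define
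$$
\psi(u)=\frac12+\frac12\,\gamma\big(Q(u)/Q_0\big)\,\tau\big(\ell(u)\big)\in[0,1].
$$
So $\psi=1$ when $q$ lies well inside the positive phase, and $\psi=0$ when it lies well inside the negative phase. We consider the functionals
$$
F_{t,f}=E_t-f\circ\psi,\qquad f\in C^\infty([0,1]),\quad|f'|\le a.
$$
Their differential is $dE+\lambda\,dQ-\kappa\,\ell$, where the numbers $\lambda$ and $\kappa$ depend on $u$. Once $Q_0$ is fixed, we choose $a>0$ so small that $|\lambda|\le\lambda_0$ and $|\kappa|\le1$ for all $u$.

\begin{lem}\label{lem:side}
If $Q_0$ is small enough, the following holds for small $\eps$. A critical point $u$ of $F_{t,f}$ is a solution for some $g_\lambda$ with $|\lambda|\le\lambda_0$. Its index as a solution exceeds its index for $F_{t,f}$ by at most $2$. If $0<\psi(u)<1$, then $Q(u)\ge Q_0/2$.
\end{lem}

\begin{proof}
The function $u$ solves the Allen--Cahn equation of $g_\lambda$ with a bounded forcing term coming from $\kappa\phi_0$. So $|u|\le2$, and $\eps|\nabla u|\le C$ on $B$, where $C$ does not depend on $Q_0$. The truncation $u^*$ of $u$ to $[-\frac12,\frac12]$ therefore satisfies
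$$
\int_B|\nabla u^*|\le\frac C\eps\int_BW(u)\le CQ(u).
$$
Suppose $Q(u)<Q_0$. Then $|u|$ is close to $1$ in measure on $B$. By the Poincar\'e inequality, $u^*$ is within $CQ_0$ of a constant in $L^1(B)$. Hence $|\ell(u)|>\frac12$ if $Q_0$ and $\eps$ are small. So $\kappa=0$, and $\psi(u)\in\{0,1\}$ if $Q(u)\le Q_0/2$. If $Q(u)\ge Q_0$, then $\kappa=0$ because the factor $\gamma$ vanishes. Finally, the Hessians of $F_{t,f}$ and of $E+\lambda Q$ at $u$ differ by a form of rank at most $2$.
\end{proof}

\subsection{The degree argument}

Put $\eta=a/30$ and take $K$ from Proposition~\ref{prop:tame}. Fix a small $\eps$. We prove Theorem~\ref{th:index} with $K'=K+3$. By Lemma~\ref{lem:side}, it is enough to derive a contradiction from the following assumption.
\begin{itemize}
\item[($*$)] No $F_{t,f}$ has a critical point of index at most $K+1$ with $0<\psi<1$.
\end{itemize}
At a point where $\psi\in\{0,1\}$ we have $d\psi=0$. So the critical points of $F_{t,f}$ of index at most $K+1$ are critical points of $E_t$.

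We identify all the affine spaces with $H^1_0(M_R)$, by subtracting extensions of the $b_t$ that depend continuously on $t$. The functionals $F_{t,f}$ are then $C^2$ and coercive, with Fredholm Hessians. They depend continuously on $(t,f)$, uniformly on bounded sets, and they satisfy the Palais--Smale condition over compact sets of parameters.

We use the following consequence of Morse theory and of the Marino--Prodi approximation \cite{MaPr,Cha}. If all critical points of such a functional $F$ with values in $[c,c']$ have index greater than $K+1$, then $H_j(\{F<c'\},\{F<c\})=0$ for $j\le K+1$. In that case the two sublevel sets have the same finite dimensional homology in degrees $j\le K$. Also, by the Lyapunov--Schmidt reduction and Sard's theorem, the critical values of $E_t$ form a compact set of measure zero.

Put $Y_f=\{F_{t,f}<0\}$. For a constant $c$ this is $Y_c=\{E_t<c\}$. Below, $j$ always satisfies $0\le j\le K$.

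\begin{lem}\label{lem:deform}
Let $t$ and $f_1\le f_2$ vary continuously. Suppose that $F_{t,f_1}$ and $F_{t,f_2}$ never have a critical point of index at most $K+1$ at level $0$. Then $\dim H_j(Y_{f_2},Y_{f_1})$ is finite and constant.
\end{lem}

\begin{proof}
By compactness, there are no such critical points at levels in $[-\delta,\delta]$, for some $\delta>0$. If $F$ and $F'$ correspond to nearby parameters, then
$$
\{F<-\delta/2\}\subset\{F'<0\}\subset\{F<\delta/2\}\subset\{F'<\delta\}.
$$
The composite of any two consecutive inclusions is an isomorphism on $H_j$. Hence so is each inclusion. The five lemma gives the same conclusion for pairs.
\end{proof}

Fix $t$. From now on $c,c',c''$ denote regular values of $E_t$. By ($*$), the lemma applies as long as the values of $f_1$ and $f_2$ at $0$ and $1$ are regular. So the dimension depends only on these four values.

For $c<c'\le c+6\eta$ define
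$$
b_j^\pm(c,c')=\dim H_j(Y_{f^\pm},Y_c),\qquad\chi^\pm(c,c')=\sum_{j=0}^K(-1)^jb_j^\pm(c,c').
$$
Here $f^+$ is non-decreasing from $c$ to $c'$, and $f^-$ is non-increasing from $c'$ to $c$. Since $a=30\eta$, the variation of these functions can be confined to any given third of $[0,1]$.

Take $f^+=c$ on $[0,\frac23]$ and $f^-=c$ on $[\frac13,1]$. Then $Y_{f^+}\cap Y_{f^-}=Y_c$. The union is $Y_f$, where $f=f^++f^--c$ has the value $c'$ at both ends. The Mayer--Vietoris sequence and Lemma~\ref{lem:deform} give
\begin{equation}\label{eq:split}
b_j^+(c,c')+b_j^-(c,c')=\dim H_j(Y_{c'},Y_c).
\end{equation}

Next let $c<c'<c''\le c+6\eta$. Let $c\le f_1\le f_2$ both equal $c$ at $0$, with $f_1(1)=c'$ and $f_2(1)=c''$. Then
\begin{equation}\label{eq:excision}
\dim H_j(Y_{f_2},Y_{f_1})=b_j^+(c',c'').
\end{equation}
Indeed, we may take $f_1=c'$ on $[\frac13,1]$ and $f_2=f_1$ on $[0,\frac23]$. By excision, both sides of \eqref{eq:excision} are then computed by the same pair of subsets of $\{\psi>\frac13\}$.

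Let $\beta^+(c,c',c'')$ be the rank of the composite map
$$
H_{K+1}(Y_{f_2},Y_{f_1})\longrightarrow H_K(Y_{f_1})\longrightarrow H_K(Y_{f_1},Y_c).
$$
Define $\beta^-$ in the same way, exchanging the two ends of $[0,1]$. By \eqref{eq:excision} and the exact sequence of a triple,
\begin{equation}\label{eq:triple}
\chi^\pm(c,c')+\chi^\pm(c',c'')-\chi^\pm(c,c'')=(-1)^K\beta^\pm(c,c',c'').
\end{equation}
In particular, $\beta^\pm$ does not depend on the choice of $f_1$ and $f_2$.

\begin{lem}\label{lem:beta}
If $c'-c\ge\eta$ and $c''-c'\ge\eta$, then $\beta^\pm(c,c',c'')$ depends only on $c'$. Denoting it by $\beta^\pm(c')$, we have $\beta^+(c')+\beta^-(c')=\dim H_K(Y_{c'})$.
\end{lem}

\begin{proof}
The rank of the boundary map of a triple can only grow when the largest set is enlarged or the smallest set is shrunk. By \eqref{eq:excision} and \eqref{eq:triple}, the numbers $\beta^+$ for nested intervals can all be computed from one nested family of sets $Y_f$, with a common value $f(0)$. So $\beta^+$ is non-decreasing in $c''$ and non-increasing in $c$. The same holds for $\beta^-$.

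By \eqref{eq:split} and \eqref{eq:triple}, the sum $\beta^++\beta^-$ is the rank of
$$
H_{K+1}(Y_{c''},Y_{c'})\longrightarrow H_K(Y_{c'})\longrightarrow H_K(Y_{c'},Y_c).
$$
By Proposition~\ref{prop:tame}, the first map is onto and the second is injective. So the sum equals $\dim H_K(Y_{c'})$. Both terms are monotone in the same direction, so both are constant.
\end{proof}

Put $k(c,c')=\chi^+(c,c')-(-1)^K\beta^+(c')$. By \eqref{eq:triple} and Lemma~\ref{lem:beta},
\begin{equation}\label{eq:additive}
k(c,c')+k(c',c'')=k(c,c'')
\end{equation}
whenever both gaps are at least $\eta$ and their sum is at most $6\eta$.

There is therefore a unique integer valued function $J$ on the regular values which vanishes on negative numbers and satisfies
$$
J(c')-J(c)=k(c,c')\qquad\text{for }\eta\le c'-c\le4\eta.
$$
We construct it on successive intervals of length $\eta$. We must check that $J(c)+k(c,c')$ takes the same value for two choices $c_1<c_2$ of $c$ in $[c'-4\eta,c'-\eta]$. If $c_2-c_1\ge\eta$, this follows from \eqref{eq:additive}. Otherwise, use \eqref{eq:additive} to compare both choices with a regular value in $(c_1-2\eta,c_1-\eta)$.

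For $c>A$ the set $Y_c$ has the homology of a point. By \eqref{eq:split} and Lemma~\ref{lem:beta}, $J$ is constant on $(A,\infty)$. We call this constant $\deg(t)$. It is a finite integer combination of numbers $b_j^+(c,c')$. The finitely many values involved stay regular when $t$ moves a little. By Lemma~\ref{lem:deform}, $\deg(t)$ is locally constant, hence constant on $[-R-1,R+1]$.

Let $t=R+1$, so that $b_t=-1$. By Lemma~\ref{lem:energy}, each critical point of $E_t$ has energy $o(1)$. By the Poincar\'e inequality for $\Phi(u)$, it is close to $-1$ in $L^1$, and so it has $\psi=0$. Thus Lemma~\ref{lem:deform} allows us to move the value $f(1)$ freely, and to deform $f^+$ to the constant $c$. All the $b_j^+$ vanish, and $\deg(R+1)=0$.

Let $t=-R-1$. In the same way all the $b_j^-$ vanish. So $b_j^+(c,c')=\dim H_j(Y_{c'},Y_c)$ and $\beta^+(c')=\dim H_K(Y_{c'})$. The exact sequence of the pair and Proposition~\ref{prop:tame} now give
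$$
J(c)=\sum_{j<K}(-1)^j\dim H_j(Y_c).
$$
Hence $\deg(-R-1)=1$. This contradiction proves Theorem~\ref{th:index}.

\section{Minimal hypersurfaces with one planar end}\label{sec:flat}

We say that a hypersurface or an integral varifold $\Sigma$ in $M$ has \emph{one planar end} if it has two properties. Outside a compact set, it is a smooth connected hypersurface of multiplicity one. For any $s_i\to\infty$, a subsequence of $s_i^{-1}\Sigma$ converges to a hyperplane through the origin, in $C^2$ and with multiplicity one, on compact subsets of $\R^m\setminus\{0\}$.

Let $\boG$ be the set of smooth metrics on $M$ that are asymptotically flat in the given chart and have no closed embedded minimal hypersurface. We give it the Whitney (strong) $C^\infty$ topology. By \eqref{eq:Z} it is open in the space of all metrics, so it is a Baire space. Recall that $4\le\dim M\le7$.

\begin{thm}\label{th:closing}
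Let $g\in\boG$ and $q\in M$. Every neighborhood of $g$ contains a metric $g'$, equal to $g$ outside a compact set, such that $(M,g')$ contains a smooth, connected, properly embedded minimal hypersurface through $q$ with one planar end.
\end{thm}

\begin{thm}\label{th:generic}
For $g$ in a residual subset of $\boG$, the union of the smooth, connected, properly embedded minimal hypersurfaces with one planar end is dense in $M$.
\end{thm}

\begin{thm}\label{th:points}
Let $g\in\boG$ and $q_1,\dots,q_{n+1}\in M$. There is a stationary integral $n$-varifold with one planar end whose support is connected and contains all the $q_i$.
\end{thm}

To let $R$ go to infinity we adapt the blow-down argument of \cite[Section~2]{ChKe}.

\begin{prop}\label{prop:compact}
Let $R_i\to\infty$ and $\lambda_i\to0$. Let $V_i$ be stationary integral varifolds in the interior of $(M_{R_i},g_{\lambda_i})$ which satisfy \eqref{eq:mass}, and whose supports meet a fixed compact set. Then a subsequence converges to a stationary integral varifold $V$ of $(M,g)$, with connected support and one planar end. Outside a compact set, the convergence is locally smooth with multiplicity one.
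\end{prop}

\begin{proof}
Put $I_i(s)=\int_{M_s}\Div_PZ\,dV_i$ and $\Theta_i(s)=I_i(s)/(n\omega_ns^n)$. Test stationarity with radial cutoffs of $Z$. For $s>2\rho$ this gives, in the sense of distributions,
$$
I_i(s)=\frac d{ds}\int_{M_s\setminus M_{2\rho}}r\,|\nabla^Pr|^2\,dV_i.
$$
At infinity $\Div_PZ\to n$ and $|\nabla r|\to1$. So there is $s_0$ such that
\begin{equation}\label{eq:monotone}
s^{\frac12-n}I_i(s)\quad\text{is non-decreasing on }[s_0,R_i).
\end{equation}

By Allard's theorem \cite{All}, there is $\delta_0>0$ such that no stationary integral varifold of $\R^m$ has density at infinity in $(1,1+\delta_0)$. Let $0<\delta<\delta_0$. We claim that there is $s_\delta$ such that $\Theta_i<1+\delta$ on $[s_\delta,R_i)$ for large $i$.

Suppose not. Let $s_i$ be the largest radius with $\Theta_i(s_i)\ge1+\delta$. Along a subsequence $s_i\to\infty$, and $R_i/s_i\to l\in(1,\infty]$ by \eqref{eq:mass}. The varifolds $s_i^{-1}V_i$ subconverge to a stationary integral varifold in $B(0,l)\setminus\{0\}$. By \eqref{eq:monotone}, their mass inside radius $s$ is $O(s^{n-1/2})$. So no mass is lost at the origin, and the limit is stationary in $B(0,l)$. Its density ratio at radii in $(1,l)$ is at least $1+\delta$ by the monotonicity formula, and at most $1+\delta$ by the choice of $s_i$. This contradicts \eqref{eq:mass} if $l<\infty$, and the choice of $\delta_0$ if $l=\infty$. The claim is proved.

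By the claim and \eqref{eq:Z}, the $V_i$ have locally bounded mass. A subsequence converges to a stationary integral varifold $V$. The supports converge too, so $V\ne0$. By \eqref{eq:monotone} applied to $V$, its support meets every large coordinate sphere. Each blow-down of $V$ is thus a stationary integral varifold of $\R^m$ that contains the origin and has all density ratios at most $1$. So it is a hyperplane of multiplicity one. Allard's theorem shows that $V$ has one planar end, and that the convergence is smooth there. By \eqref{eq:Z} the support has no compact component, so it is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:closing}]
Let $\boU$ be an open neighborhood of $g$. For $p$ near $q$, choose diffeomorphisms $\Psi_p$ with $\Psi_p(q)=p$ and $\Psi_q=\mathrm{id}$, supported in a fixed ball and smooth in $p$. Take the ball $B$ so small that $\Psi_p^*g\in\boU$ for all $p$ in the closure of $2B$.

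Let $R_i\to\infty$. Apply Theorem~\ref{th:index} in $M_{R_i}$ with $\lambda_0=1/i$, and let $\eps\to0$ with $i$ fixed. The energy and the index stay bounded. By Theorem~\ref{th:limit} we get $|\lambda_i|\le1/i$ and a stationary integral varifold $V_i$ for $g_{\lambda_i}$, which satisfies \eqref{eq:mass}. Its support $\Sigma_i$ is a smooth embedded minimal hypersurface of the interior of $M_{R_i}$. The lower bound on $Q$ shows that $\Sigma_i$ contains a point $p_i\in\spt\phi$.

Let $V$ be the limit given by Proposition~\ref{prop:compact}. It may be singular in a compact set, and we use only its end. Fix a large $s$. For large $i$, in the annulus $\{s<r<4s\}$, $\Sigma_i$ is the normal graph over $V$ of a function that tends smoothly to $0$. Multiply this function by a fixed cutoff. This gives a smooth properly embedded hypersurface $\Sigma_i'$, equal to $\Sigma_i$ in $M_{2s}$ and to $V$ outside $M_{3s}$. It has one planar end. It is connected, because a compact component would contradict \eqref{eq:Z}.

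The mean curvature $H_i$ of $\Sigma_i'$ for $g_{\lambda_i}$ is supported in $\{2s\le r\le3s\}$ and tends smoothly to $0$. Using a tubular neighborhood, choose functions $w_i\to0$ in $C^\infty$, supported in $\{s<r<4s\}$, such that $H_i+n\,\partial_\nu w_i=0$ on $\Sigma_i'$. Then $\Sigma_i'$ is minimal for $g_i'=e^{2w_i}g_{\lambda_i}$.

The metrics $g_i'$ agree with $g$ outside $M_{4s}$ and converge smoothly to $g$. So for large $i$ the metric $g'=\Psi_{p_i}^*g_i'$ lies in $\boU$. The hypersurface $\Psi_{p_i}^{-1}(\Sigma_i')$ is minimal for $g'$ and contains $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
Let $U\subset M$ be open and non-empty. Let $\boG_U\subset\boG$ be the set of metrics for which a hypersurface of the stated kind meets $U$. By Theorem~\ref{th:closing}, $\boG_U$ is dense. We show that each $g\in\boG_U$ is a limit of interior points of $\boG_U$. The theorem then follows by letting $U$ run over a countable basis.

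Let $\Sigma$ be the hypersurface for $g$. It is two-sided. Otherwise, capping it off along a large sphere would give a non-zero class in $H_n(M)$, and minimizing area in this class would give a closed minimal hypersurface.

Let $\mathcal L=\Delta+|A_\Sigma|^2+\Ric(\nu,\nu)$ be the Jacobi operator. Extend $r$ to a positive function on $M$. On the planar end,
$$
\mathcal L\,r^{-b}=\big(b(b+2-n)+o(1)\big)\,r^{-b-2}.
$$
Since $n\ge3$, there is a compactly supported $\zeta\ge0$ on $\Sigma$ with $(\mathcal L-\zeta)r^{-b}\le-c\,r^{-b-2}$ everywhere, for $b=\frac12$ and $b=\frac14$. Let $C^{k,\alpha}_{\delta}$ be the scale invariant H\"older space of functions of size $O(r^\delta)$. By the maximum principle and Schauder estimates,
$$
\mathcal L-\zeta:C^{2,\alpha}_{-1/2}(\Sigma)\to C^{0,\alpha}_{-5/2}(\Sigma)
$$
is an isomorphism. Here $r^{-1/2}$ is a barrier for existence and $r^{-1/4}$ gives uniqueness. Multiplication by $\zeta$ is compact. By the analytic Fredholm theorem, $\mathcal L-s\zeta$ is an isomorphism for all $s$ outside a discrete set.

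Let $d$ be the signed distance to $\Sigma$, and extend $\zeta$ with compact support in a tubular neighborhood. For the metric $\tilde g=e^{s\zeta d^2/n}g$, the hypersurface $\Sigma$ is still minimal, and its Jacobi operator is $\mathcal L-s\zeta$. Choose $s$ arbitrarily small so that this is an isomorphism. Let $h$ be a symmetric tensor with $\sum_{j\le4}\sup r^{3/2+j}|\nabla^jh|$ small. The implicit function theorem gives a normal graph over $\Sigma$, small in $C^{2,\alpha}_{-1/2}$, that is minimal for $\tilde g+h$. It is properly embedded, has one planar end, and meets $U$. The metrics $\tilde g+h$ include a Whitney neighborhood of $\tilde g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:points}]
Fix a large $R$ and a small $\eps$. We have $b_{-\omega,-t}=-b_{\omega,t}$, and $b_{\omega,t}$ does not depend on $\omega$ when $|t|=R+1$. So these functions form an odd continuous family $b_p$, $p\in\S^{n+1}$. Extend it to the unit ball of $\R^{n+2}$ by $b_{sp}=sb_p$, and let $\bar b_p$ be the harmonic extension of $b_p$ to $M_R$. For $|p|\le1$ and $v\in C^0(M_R)$ with $\|v\|\le3$, put $u=\bar b_p+v$ and
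$$
G(p,v)=\Big(\big(u(q_1),\dots,u(q_{n+1}),0\big),\ v-\eps^{-2}\Delta^{-1}W'(u)\Big).
$$
Here $\Delta^{-1}$ is the inverse with zero boundary values.

The map $G$ is an odd compact perturbation of the identity, and its image lies in a hyperplane. By Borsuk's theorem for the Leray--Schauder degree \cite[Section~8]{Dei}, $G$ has a zero on the boundary of its domain. There $u$ is a solution, so $|u|\le1$ and $\|v\|\le2$. Hence $|p|=1$.

We have found a solution with boundary values $b_{\omega,t}$ that vanishes at each $q_i$. Let $\eps\to0$, using Lemma~\ref{lem:energy} and Theorem~\ref{th:limit}. The support of the limit contains all the $q_i$. We conclude by letting $R\to\infty$ and applying Proposition~\ref{prop:compact}.
\end{proof}

\appendix

\section{Two estimates for the flow}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:disc}]
Let $0\le\phi\le1$ be a smooth function with compact support in $U\times(0,t_1]$, equal to $1$ on the given compact set. Put $\delta=\eps^{3/4}$, $\zeta=\eps^{5/4}\phi^{-6}$ and $G(u)=1-u^2$. Rescale lengths by $1/\eps$ and time by $1/\eps^2$. Then $\partial_tu=\Delta u-W'(u)$ and $|\Ric|\le C\eps^2$. Interior estimates give $|\nabla u|\le C$ on $\spt\phi$. We claim that
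$$
w=\tfrac12|\nabla u|^2-W(u)-\delta G(u)-\zeta\le0.
$$

Otherwise $w$ has a positive maximum in $\{\phi>0\}$. At that point $\zeta\le C$, so $\phi\ge c\eps^{5/24}$ and
$$
|\nabla\zeta|+|(\partial_t-\Delta)\zeta|\le C\eps^{19/24}\zeta.
$$
Also $|\nabla u|^2\ge2W+2\zeta$, which gives $|W'+\delta G'|\le C|\nabla u|$. From $\nabla w=0$ we get $\nabla^2u(\nabla u)=(W'+\delta G')\nabla u+\nabla\zeta$. Hence $|\nabla^2u|^2\ge(W'+\delta G')^2-C|\nabla\zeta|$. Bochner's formula and the inequality $G'W'\ge0$ now give
\begin{align*}
0\le(\partial_t-\Delta)w
&=-|\nabla^2u|^2+W'^2-\Ric(\nabla u,\nabla u)+\delta G'W'-2\delta|\nabla u|^2-(\partial_t-\Delta)\zeta\\
&\le-\delta|\nabla u|^2+C\eps^{19/24}\zeta
\le\big(-2\eps^{18/24}+C\eps^{19/24}\big)\zeta.
\end{align*}
This is impossible for small $\eps$, and the claim follows. In the original scale, on the compact set,
$$
\xi\le\eps^{-1/4}(1-u^2)+\eps^{1/4}\le2\eps^{1/4}(1+e).\qedhere
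$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
We follow Ilmanen's version \cite{Ilm} of Huisken's monotonicity formula. Constants may depend on $N$, $A$ and $t_1$. Let $\mu_t=e\,d\mathrm{vol}$ at time $t$. Along the flow, $\Div T=-\eps\,\partial_tu\,\nabla u$. For $\phi=\exp(w)$, integrating by parts and completing a square gives
$$
\frac d{dt}\int\phi\,d\mu_t\le\int\phi\Big[\big(\partial_tw+\Delta w+|\nabla w|^2\big)e-\eps\nabla^2w(\nabla u,\nabla u)\Big].
$$
Take $\phi=\tau^{-n/2}\exp(-p_x/4\tau)$ with $\tau=t_0-t$. Here $p_x$ is smooth, comparable to $d^2=d(x,\cdot)^2$, and equal to $d^2$ on a ball of fixed radius about $x$. On that ball the bracket is $\xi/2\tau+O(d^2/\tau)\,e$, and $\phi\,d^2/\tau\le\tau^{-1/2}\phi+C$. Elsewhere the integrand is at most $Ce$. By Lemma~\ref{lem:disc}, the function $I(t)=\int\phi\,d\mu_t$ satisfies
$$
I'\le C\big(\tau^{-1/2}+\eps^{1/4}\tau^{-1}\big)I+C\tau^{-1/2}\qquad\text{on }[t_1/2,t_1].
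$$
Since $\eps^{1/4}|\log\eps|$ is bounded, Gronwall's lemma gives
\begin{equation}\label{eq:huisken}
I(t)\le C\,I(t')+C\sqrt{t_0-t'}
\end{equation}
whenever $t_1/2\le t'\le t\le t_1$ and $\eps^2\le t_0-t\le1$.

First take $t'=t_1/2$ and $t_0=t+s^2$. This yields
\begin{equation}\label{eq:ahlfors}
\mu_t(B(x,s))\le Cs^n\qquad\text{for }t\in[3t_1/4,t_1]\text{ and }s\ge\eps.
\end{equation}

Next let $x\in S$ and $t_0=t_1+\eps^2$. The bound $\eps|\nabla u|\le C$ gives $I(t_1)\ge c$. By \eqref{eq:huisken}, there is $r_1>0$ such that $I(t_1-r^2)\ge c'$ for $\eps\le r\le r_1$. Sum this inequality over the points $x$ of an $r$-separated subset of $S\cap B(z,s)$. The sum of the kernels is at most
$$
Cr^{-n}\exp\big(-c\,d(\cdot,B(z,s))^2/r^2\big).
$$
By \eqref{eq:ahlfors}, its integral against $\mu_{t_1-r^2}$ is at most $C(s/r)^n$. This proves the lemma for $r\le r_1$. For $r\ge r_1$ it follows from the compactness of $N$.
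\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BMS} U. Bauer, A. M. Medina-Mardones and M. Schmahl, \emph{Persistent homology for functionals}, arXiv:2107.14247.

\bibitem{Cha} K.-C. Chang, \emph{Infinite dimensional Morse theory and multiple solution problems}, Birkh\"auser, 1993.

\bibitem{ChKe} O. Chodosh and D. Ketover, \emph{Asymptotically flat three-manifolds contain minimal planes}, Adv. Math. \textbf{337} (2018).

\bibitem{Dei} K. Deimling, \emph{Nonlinear functional analysis}, Springer, 1985.

\bibitem{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. \textbf{32} (2022).

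\bibitem{EiKo} M. Eichmair and T. Koerber, \emph{Schoen's conjecture for limits of isoperimetric surfaces}, arXiv preprint, 2023.

\bibitem{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. \textbf{108} (2018).

\bibitem{HSY1} S. He, Y. Shi and H. Yu, \emph{Foliation of area minimizing hypersurfaces in asymptotically flat manifolds and Schoen's conjecture}, arXiv:2406.16242.

\bibitem{HSY2} S. He, Y. Shi and H. Yu, \emph{Foliation of area-minimizing hypersurfaces in asymptotically flat manifolds of higher dimension}, arXiv:2603.07681.

\bibitem{HuTo} J. E. Hutchinson and Y. Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000).

\bibitem{Ilm} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. \textbf{38} (1993).

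\bibitem{IMN} K. Irie, F. C. Marques and A. Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018).

\bibitem{MaPr} A. Marino and G. Prodi, \emph{Metodi perturbativi nella teoria di Morse}, Boll. Un. Mat. Ital. \textbf{11} (1975).

\bibitem{MMN} F. C. Marques, R. Montezuma and A. Neves, \emph{Morse inequalities for the area functional}, J. Differential Geom. \textbf{124} (2023).

\bibitem{MaRo} L. Mazet and H. Rosenberg, \emph{Minimal planes in asymptotically flat three-manifolds}, arXiv:1804.05658.

\bibitem{Mod} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. \textbf{98} (1987).

\bibitem{ToTr} F. Tomi and A. J. Tromba, \emph{Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. \textbf{158} (1978).

\bibitem{ToWi} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. \textbf{668} (2012).

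\bibitem{Wei} J. Weigt, \emph{Variation of the uncentered maximal characteristic function}, Rev. Mat. Iberoam. \textbf{38} (2022).

\bibitem{Whi1} B. White, \emph{New applications of mapping degrees to minimal surface theory}, J. Differential Geom. \textbf{29} (1989).

\bibitem{Whi2} B. White, \emph{Which ambient spaces admit isoperimetric inequalities for submanifolds?}, J. Differential Geom. \textbf{83} (2009).

\end{thebibliography}

\end{document}
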